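\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\R{\mathbb{R}}
\def\Sph{\mathbb{S}}
\def\E{\mathcal{E}}
\def\e{\epsilon}
\def\G{\Gamma}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sdim}{s-dim}

\numberwithin{equation}{section}

\title{Lipschitz parametrizability of Sobolev maps and attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of arc length parameterization in every dimension: a map from $\R^n$ or $\Sph^n$ into a metric space with gradient in $L^p$, $p>n$, becomes Lipschitz after a homeomorphic change of variable. We use it to parameterize attractors of infinite iterated function systems by cubes, to find the best H\"older exponent for quasispheres, and to show that a proper geodesic space with a quadratic isoperimetric inequality is Lipschitz $1$-connected.
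\end{abstract}

\maketitle

\section{Introduction}

One way to measure the complexity of a set is to ask how regular a map from an interval or a cube onto it can be. For intervals this question is tractable largely because the variable can be changed. A path of finite length becomes Lipschitz when it is run at constant speed, and a path of finite $s$-variation becomes $\frac1s$-H\"older after a change of time \cite[Chapter 5]{FV}.

The idea has been applied extensively to fractals. Let $\mathcal F=\{\phi_i\}$ be a finite or countable family of contractions of a compact metric space $Y$, with $\Lip(\phi_i)\in(0,1)$. We call $\mathcal F$ an \emph{iterated function system}. Its \emph{attractor} and its \emph{similarity dimension} are
\[ K=\bigcup_{(i_k)}\bigcap_{k=1}^\infty\phi_{i_1}\circ\cdots\circ\phi_{i_k}(Y),\qquad \sdim(\mathcal F)=\inf\Big\{t\geq0:\sum_i\Lip(\phi_i)^t\leq1\Big\};\]
see \cite{Hutchinson,MU}. A connected attractor of a finite system is a curve, by a theorem of Hata \cite{Hata}. Following work of Remes \cite{Remes}, Badger and Vellis \cite{BV} showed that it is a $\frac1s$-H\"older curve for every $s>\sdim(\mathcal F)$. Shaw and Vellis \cite{SV} extended this to infinite systems, under the necessary assumption that a single $\frac1s$-H\"older curve in $K$ meets every $\phi_i(K)$. Their proof first builds a continuous parameterization, and then gives each of its pieces the right amount of time.

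Much less is known about parameterizations by $[0,1]^n$ when $n\geq2$. There are constructions which follow a tree, going back to Kaufman \cite{Kaufman} (see also \cite{BS,BK}), and there are now sharp H\"older maps between cubes \cite{BP,Shchepin}. What has been missing is the change of variable. The difficulty is that $L^p$ control of a gradient is a statement about volume, while a Lipschitz bound concerns lengths in all directions. The natural two-sided statements are false. Not every function bounded away from $0$ and $\infty$ is the Jacobian of a bi-Lipschitz map \cite{BuK,McM}, not every $A_1$ weight is comparable to a quasiconformal Jacobian \cite{Bishop}, and very regular metric surfaces can fail to have bi-Lipschitz parameterizations \cite{Semmes,Laakso}. In the plane one can increase the \emph{area} of an arbitrary small set in a controlled way \cite{ACP,FK}, but this may stretch the set in one direction only.

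The main result of this paper is that the change of variable nevertheless exists. Following Reshetnyak \cite{Resh}, we call a function $g\geq0$ a \emph{gradient bound} for a continuous map $f$ into a metric space $(X,d)$ if, for every $z\in X$, the function $u=d(z,f(\cdot))$ is in $W^{1,1}_{\rm loc}$ and $|\nabla u|\leq g$ almost everywhere.

\begin{theorem}\label{thm:main}
Let $2\leq n<p<\infty$, let $M$ be $\R^n$ or $\Sph^n$, and let $g\in L^p(M)$ be nonnegative. There exists a Lipschitz homeomorphism $h:M\to M$ such that
\[\Lip(f\circ h)\leq C(n,p)\,\|g\|_{L^p(M)}\]
for every metric space $X$ and every continuous $f:M\to X$ with gradient bound $g$.
\end{theorem}

The range of $p$ is sharp, since continuous $W^{1,n}$ maps can have images of arbitrarily large dimension \cite{HT}. The inverse of $h$ is in general not Lipschitz. A localized version is given in Theorem \ref{thm:local}.

Our first application is a version of the Shaw--Vellis theorem for cubes. The case $s=n$ concerns Lipschitz maps.

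\begin{theorem}\label{thm:ifs}
Let $\mathcal F=\{\phi_i\}$ be a finite or infinite iterated function system with compact attractor $K$, and let $s\geq n\geq2$ with $s>\sdim(\mathcal F)$. Then $K$ is the image of $[0,1]^n$ under an $\frac ns$-H\"older map if and only if there exists an $\frac ns$-H\"older map $\gamma:[0,1]^n\to K$ whose image contains some point $o$ together with all the points $\phi_i(o)$.
\end{theorem}

Since $h$ is a homeomorphism, Theorem \ref{thm:main} also produces injective parameterizations, which tree constructions cannot do. Recall that a homeomorphism $f:\Sph^n\to X$ is \emph{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$, the inequality $|x-y|\leq t|x-z|$ implies $d(f(x),f(y))\leq\eta(t)d(f(x),f(z))$. A space is \emph{Ahlfors $n$-regular} if balls of radius $r\leq\diam X$ have Hausdorff $n$-measure comparable to $r^n$.

\begin{theorem}\label{thm:spheres}
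Let $n\geq2$ and let $X$ be a quasisymmetric image of $\Sph^n$.
\begin{enumerate}
\item For every $s$ greater than the upper box dimension of $X$, there exists an $\frac ns$-H\"older homeomorphism $\Sph^n\to X$.
\item If $X$ is Ahlfors $n$-regular, there exists a Lipschitz homeomorphism $\Sph^n\to X$.
\end{enumerate}
\end{theorem}

If $s$ is less than the upper box dimension, there is not even an $\frac ns$-H\"older surjection. By the uniformization theorem of Bonk and Kleiner \cite{BoK}, part (2) applies to every Ahlfors $2$-regular, linearly locally contractible metric $2$-sphere. Thus, although such a sphere need not have a bi-Lipschitz parameterization, one of the two inequalities can always be achieved.

The last application concerns fillings of loops. A space $X$ satisfies a \emph{quadratic isoperimetric inequality} if every Lipschitz loop of length $\ell$ bounds a Sobolev $W^{1,2}$ disk of area at most $C\ell^2$. It is \emph{Lipschitz $1$-connected} if every $L$-Lipschitz map $\Sph^1\to X$ has a $C'L$-Lipschitz extension to the disk. The second property easily implies the first. In the other direction, Lytchak, Wenger, and Young \cite{LWY} obtained $\alpha$-H\"older extensions for every $\alpha<1$. To our knowledge, the case $\alpha=1$ has remained open.

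\begin{theorem}\label{thm:isop}
Every proper geodesic metric space that satisfies a quadratic isoperimetric inequality is Lipschitz $1$-connected, with a constant depending only on the isoperimetric constant.
\end{theorem}

We do not know whether $L^p$ can be replaced by the Lorentz space $L^{n,1}$ in Theorem \ref{thm:main}.

Section \ref{sec:reparam} contains the proof of Theorem \ref{thm:main}, and the three applications are derived in Section \ref{sec:appl}.

\subsection{Notation}
Balls $B=B(x,r)$ are open, and $tB=B(x,tr)$. We write $|E|$ for the Lebesgue measure of $E$, and $d_V(x)=\dist(x,\R^n\setminus V)$. On $\Sph^n$, the geodesic distance is written $|x-y|$. For a matrix $F$, we denote by $|F|$ its operator norm and by $F^\top$ its transpose. Inequalities between symmetric matrices are inequalities of quadratic forms, and $(a\otimes b)z=(b\cdot z)a$. Diffeomorphisms are smooth.

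In Section \ref{sec:reparam}, the letters $C$ and $c$ denote positive constants that depend only on $n$ and $p$ and may change between occurrences, and $O(t)$ is a number or a matrix of norm at most $Ct$.

\section{Reparametrizations of Sobolev maps}\label{sec:reparam}

Fix $2\leq n<p<\infty$. We deduce Theorem \ref{thm:main} from the following statement.

\begin{theorem}\label{thm:local}
For each $\eta\in(0,1)$ there exists $\e=\e(n,p,\eta)>0$ with the following property. If $g:\R^n\to[0,\infty)$ is Borel and $\int_{\{g>1\}}g^p\leq\e$, then there exists a homeomorphism $h$ of $\R^n$ such that
\begin{enumerate}
\item $|h(x)-x|\leq\eta$ for all $x$, and $h(x)=x$ if $\dist(x,\{g>1\})\geq\eta$;
\item if $\Omega\subset\R^n$ is open and $u\in W^{1,1}_{\rm loc}(\Omega)$ is continuous with $|\nabla u|\leq\max\{g,1\}$ almost everywhere, then $u\circ h$ is locally $(1+\eta)$-Lipschitz on $h^{-1}(\Omega)$.
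\end{enumerate}
\end{theorem}

Taking $u$ linear shows that $h$ is $(1+\eta)$-Lipschitz.

The map $h^{-1}$ has to stretch a small set in all directions while shrinking almost nothing. Adding the gradient of a convex function to the identity shrinks nothing, but may stretch only one direction. For example, it can thicken a thin neighborhood of a segment, which has to buckle in order to become longer. We make it buckle by corrugations, in the spirit of Nash \cite{Nash}. The key observation is that a corrugation costs almost nothing if it moves points in a direction that has already been stretched much more than another one.

\subsection{Stretching in one direction}

The first lemma plays the role that the covering theorem of Alberti, Cs\"ornyei, and Preiss \cite{ACP} plays in the plane. It combines the Monge--Amp\`ere equation, Alexandrov's estimate, and Minty's change of variables \cite{Minty}, and we claim no novelty for it.

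We use the following existence theorem (\cite[Section 7]{CNS}; see also \cite[Theorem 1.1]{Guan}). Let $\Omega$ be a ball and let $\psi$ be smooth and positive on $\overline\Omega\times\R^n$. If the problem
\[\det D^2w=\psi(y,\nabla w)\ \text{ in }\Omega,\qquad w=0\ \text{ on }\partial\Omega\]
has a smooth strictly convex subsolution vanishing on $\partial\Omega$, then it has a convex solution $w\in C^\infty(\overline\Omega)$. When $\psi$ is bounded, a quadratic polynomial is such a subsolution.

\begin{lemma}\label{lem:MA}
Let $V\subset\R^n$ be open with $|V|<\infty$, let $Z\subset V$ be compact and nonempty, and let $\Omega_0$ be a ball containing $Z$. There exists a smooth $v:\Omega_0\to\R^n$ with symmetric derivative such that
\[|v|\leq C|V|^{1/n},\qquad 0\leq Dv\leq I,\qquad \tr Dv\geq\tfrac12\ \text{ on }Z.\]
\end{lemma}

\begin{proof}
Take a smooth $\chi:\R^n\to[0,1]$, supported in $V$ and equal to $1$ on $Z$. Let $R$ be large, with $\Omega_0\subset B(0,R)$, and put $\Omega=B(0,4R)$. Let $w$ be a convex solution of
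\[\det D^2w(y)=\frac{|V|}{|\Omega|}+\chi(y+\nabla w(y))\ \text{ in }\Omega,\qquad w=0\ \text{ on }\partial\Omega.\]
By convexity, the map $\xi(y)=y+\nabla w(y)$ is injective and $\det D\xi\geq1$. Hence
\[|\nabla w(\Omega)|\leq\int_\Omega\det D^2w\leq|V|+\int_{\R^n}\chi\leq2|V|.\]
The set $\nabla w(\Omega)$ contains the ball of radius $\max|w|/(8R)$ about the origin, so $\max|w|\leq CR|V|^{1/n}$. By convexity again,
\[|\nabla w|\leq \max|w|/(2R)\leq C|V|^{1/n}\quad\text{on }\overline{B(0,2R)}.\]
For large $R$ this is at most $R$. Brouwer's theorem, applied to $y\mapsto x-\nabla w(y)$, then shows that each $x\in B(0,R)$ equals $\xi(y)$ for some $|y|\leq2R$. Define
\[v(x)=x-\xi^{-1}(x)=\nabla w(y).\]
Then $Dv(x)=I-(I+D^2w(y))^{-1}$ lies between $0$ and $I$. If $x\in Z$, then $\det D^2w(y)\geq1$. So $D^2w(y)$ has an eigenvalue at least $1$, and $Dv(x)$ has an eigenvalue at least $\frac12$.
\end{proof}

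We also need the derivative of $v$ to vary slowly on the scale $d_V$.

\begin{lemma}\label{lem:field}
Let $V,Z,\Omega_0$ be as in Lemma \ref{lem:MA} and let $\tau\in(0,1)$. There exist a smooth $v:\Omega_0\to\R^n$ and a continuous field $H$ of symmetric matrices on $\Omega_0$ such that
\begin{enumerate}
\item $|v|\leq C|V|^{1/n}$ and $|Dv-H|\leq\tau$;
\item $0\leq H\leq I$, and $\tr H\geq\frac12$ on $Z$;
\item $|D^2v|\leq C/(\tau d_V)$ on $V\cap\Omega_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\iota=\min_Zd_V>0$ and $\varrho=\iota+d_V$. There is a smooth function $\rho$ on $\R^n$ with
\[c\tau\varrho\leq\rho\leq\varrho/4,\qquad|\nabla\rho|\leq\tau,\qquad|D^2\rho|\leq C/\varrho.\]
Indeed, restrict to $\R^n\times\{\iota\}$ the regularized distance \cite[Chapter VI, Theorem 2]{Stein} to the set $(\R^n\setminus V)\times\{0\}\subset\R^{n+1}$, and multiply it by $c\tau$.

The union $Z'$ of the closed balls $\overline{B(y,\rho(y))}$, $y\in Z$, is a compact subset of $V$. Let $v_0$ be given by Lemma \ref{lem:MA} for $V$, $Z'$, and a sufficiently large ball. Fix a smooth probability density $k$ supported in $B(0,1)$ and put
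\[v(y)=\int v_0(y+\rho(y)z)k(z)\,dz,\qquad H(y)=\int Dv_0(y+\rho(y)z)k(z)\,dz.\]
Then (2) is clear, and (1) follows from the chain rule. Since $|Dv_0|\leq1$, the function $(y,t)\mapsto\int v_0(y+tz)k(z)\,dz$ has first derivatives $O(1)$ and second derivatives $O(1/t)$. Thus $|D^2v|\leq C/\rho+C/\varrho$, which gives (3).
\end{proof}

\subsection{Deformations of a ball}

Throughout this subsection, $\delta>0$ is sufficiently small in terms of $n$ and $p$. A change of variable whose inverse has derivative $F$ multiplies the $p$-energy by at most $|F^{-1}|^p\det F$. Stretching in one direction may increase this quantity, so we replace it by a larger one that rewards such stretching until the singular values differ by a factor of about $1/\delta$. For a matrix $F$ with $\det F>0$, put
\[\Sigma=(FF^\top)^{-1},\qquad a=\delta^2\tr\Sigma,\qquad \E(F)=\delta^{-p}\,\det F\,\big(\det(\Sigma+aI)\big)^{\frac p{2n}}.\]
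Let $s_1\geq\dots\geq s_n$ be the singular values of $F^{-1}$, and let $e_1,\dots,e_n$ be an orthonormal basis with $\Sigma e_i=s_i^2e_i$. Then $\E(F)=\delta^{-p}\prod_is_i^{-1}(s_i^2+a)^{p/(2n)}$. It follows that
\begin{equation}\label{eq:E1}
\E(F)\geq|F^{-1}|^p\det F,\qquad\E(I)\leq C\delta^{-p},
\end{equation}
and that
\begin{equation}\label{eq:E2}
\E\big((I+O(\delta))F(I+O(\delta))\big)=(1+O(\delta))\E(F),
\end{equation}
because the two factors multiply each singular value by $1+O(\delta)$.

Let $P=a(\Sigma+aI)^{-1}$, and denote its eigenvalues by $b_i=a/(s_i^2+a)\leq1$. We have $b_is_i^2\leq a\leq n\delta^2s_1^2$, and in particular $b_1\leq n\delta^2$. Since $|F^{-1}e_i|=s_i$ and $|F^\top e_1|=1/s_1$, we obtain for $|t|\leq C$ that
\begin{equation}\label{eq:shear}
\big(I+t\sqrt{b_i}\,e_i\otimes e_1\big)F=F\big(I+t\sqrt{b_i}\,F^{-1}e_i\otimes F^\top e_1\big)=F(I+O(\delta)).
\end{equation}
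In this sense these shears cost almost nothing. The next lemma shows that, after a random shear, every stretch decreases $\E$ on average.

\begin{lemma}\label{lem:average}
There exist $T,\kappa,c>0$, depending only on $n$ and $p$, with the following property. Let $\det F>0$ and $0\leq H\leq I$. For $i\in\{2,\dots,n\}$ and $\omega\in[0,2\pi]$ put
\[R=I+T\sqrt{b_i}\,\cos\omega\;e_i\otimes e_1,\qquad S=\kappa R^{-\top}HR^{-1}.\]
Then $0\leq S\leq I$, and the mean of $\E((I+S)F)$ over $i$ and $\omega$ is at most $(1-c\tr H)\E(F)$.
\end{lemma}

\begin{proof}
Let $\gamma=(p-n)/(2n)$ and $T^2=4(n-1)p/\gamma$. Since $\tr S\leq n\kappa(1+T)^2$, we can fix $\kappa$ so that always $p^2\tr S\leq\gamma/4$. In particular $p\tr S\leq1$ and $0\leq S\leq I$.

Put $Y=I+S$. Replacing $F$ by $YF$ replaces $\Sigma$ by $Y^{-1}\Sigma Y^{-1}$, whose trace is at most $\tr\Sigma$. As $Y^2\leq I+3S$,
\begin{align*}
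\det(Y^{-1}\Sigma Y^{-1}+aI)&=(\det Y)^{-2}\det(\Sigma+aY^2)\\
&\leq(\det Y)^{-2}\det(\Sigma+aI)\det(I+3P^{1/2}SP^{1/2})\\
&\leq(\det Y)^{-2}\det(\Sigma+aI)\,e^{3\tr(PS)}.
\end{align*}
Since $\log\det Y\geq\frac12\tr S$ and $3/(2n)\leq1$, this gives
\[\E(YF)\leq e^x\E(F),\qquad\text{where }x=-\gamma\tr S+p\tr(PS).\]

We compute in the basis $e_1,\dots,e_n$. Writing $m=T\sqrt{b_i}\cos\omega$, we have
\[S_{11}=\kappa(H_{11}-2mH_{1i}+m^2H_{ii}),\qquad S_{jj}=\kappa H_{jj}\quad\text{for }j\geq2.\]
Let $q=\sum_{j\geq2}b_jH_{jj}$. Then $\tr(PS)\leq\kappa q+n\delta^2\tr S$, and the mean of $\tr S$ is
\[\kappa\tr H+\frac{\kappa T^2q}{2(n-1)}=\kappa\tr H+\frac{2p\kappa q}{\gamma}.\]
Also $|x|\leq p\tr S\leq1$, so $x^2\leq\frac\gamma4\tr S$. If $pn\delta^2\leq\gamma/4$, then
\[e^x\leq1+x+x^2\leq1-\tfrac\gamma2\tr S+p\kappa q.\]
The mean of the right-hand side is $1-\frac12\gamma\kappa\tr H$.
\end{proof}

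We now realize the shear and the stretch by a diffeomorphism.

\begin{lemma}\label{lem:ball}
Let $\G\geq1/\delta$, and let $F$ be a matrix with $\det F>0$ and $|F|,|F^{-1}|\leq\G$. Let $B$ be a ball of radius $r$, let $V$ be an open set with $|V|\leq(\G^{-4}r)^n$, and let $\nu$ be a finite Borel measure on a nonempty compact set $Z\subset V$. There exists a diffeomorphism $\theta$ of $\R^n$, equal to the identity outside a compact subset of $B$, such that $G=F\,D\theta$ satisfies
\begin{enumerate}
\item $|G|\leq3|F|$ and $|G^{-1}|\leq(1+C\delta)|F^{-1}|$ everywhere;
\item $\int_B\E(G)\,d\nu\leq\E(F)\big((1+C\delta)\nu(B)-c\,\nu(\tfrac12B)\big)$.
\end{enumerate}
Moreover, $|D\theta|\leq3\G^2$ everywhere and $|D^2\theta|\leq C\G^5/d_V$ on $V$.
\end{lemma}

\begin{proof}
By scaling we may assume that $r=1$. We work in the variable $y=Fx$. Choose smooth functions $\chi_1,\chi_2$ with values in $[0,1]$ and compact support in $F(B)$ such that $\chi_2=1$ on $F(\frac12B)$, $\chi_1=1$ on the support of $\chi_2$, and
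\[|\nabla\chi_k|\leq C\G,\qquad|D^2\chi_k|\leq C\G^2\qquad(k=1,2).\]
Apply Lemma \ref{lem:field} to $F(V)$, $F(Z)$, and a ball containing $F(B\cup Z)$, with $\tau=1/\G$. Since $|F(V)|\leq\G^{-3n}$, the resulting field satisfies $|v|\leq C\G^{-3}$.

For $i\in\{2,\dots,n\}$ and $\omega\in[0,2\pi]$, define
\begin{align*}
R(y)&=I+\chi_1(y)\,T\sqrt{b_i}\,\cos(\G^2e_1\cdot y+\omega)\,e_i\otimes e_1,\\
\Theta(y)&=y+\G^{-2}\chi_1(y)\,T\sqrt{b_i}\,\sin(\G^2e_1\cdot y+\omega)\,e_i+\kappa\chi_2(y)R(y)^{-\top}v(y),
\end{align*}
and $\theta=F^{-1}\circ\Theta\circ F$. The matrix $\chi_2R^{-\top}$ is $O(1)$, with first derivatives $O(\G^2)$ and second derivatives $O(\G^4)$. Hence
\[D\Theta=R+\kappa\chi_2R^{-\top}H+O(\G^{-1})=(I+S)R+O(\delta),\]
where $S=\kappa R^{-\top}(\chi_2H)R^{-1}$ satisfies $0\leq S\leq I$. Both $(I+S)R$ and its inverse are $O(1)$. So by \eqref{eq:shear},
\begin{equation}\label{eq:G}
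G(x)=D\Theta(Fx)\,F=(I+O(\delta))\,(I+S(Fx))\,F\,(I+O(\delta)).
\end{equation}
This proves (1) and the bound for $D\theta$. It also shows that $\det D\theta>0$. As $\theta$ is the identity outside a compact set, it is a covering map of $\R^n$, and therefore a diffeomorphism.

For fixed $x$, apply Lemma \ref{lem:average} to the matrix $(\chi_2H)(Fx)$, which does not depend on $i$ or $\omega$. Recall that $\chi_1=1$ wherever $\chi_2\neq0$. By \eqref{eq:E2} and \eqref{eq:G}, the mean of $\E(G(x))$ over $i$ and $\omega$ is at most
\[(1+C\delta)\big(1-c\,(\chi_2\tr H)(Fx)\big)\E(F).\]
For $x\in Z\cap\frac12B$ we have $(\chi_2\tr H)(Fx)\geq\frac12$. Integrating in $x$, we find $i$ and $\omega$ for which (2) holds.

Finally, for $x\in V\cap B$ we have $d_{F(V)}(Fx)\geq d_V(x)/\G$ and $d_V(x)\leq C$. Thus
\[|D^2\Theta(Fx)|\leq C\G^2+C|D^2v(Fx)|\leq C\G^2/d_V(x),\]
and $|D^2\theta(x)|\leq\G^3|D^2\Theta(Fx)|$.
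\end{proof}

\subsection{Expansion of sets of small measure}

We apply Lemma \ref{lem:ball} at about $\log(1/\delta)$ successive scales, which is enough to overcome the factor $\delta^{-p}$ in \eqref{eq:E1}. The scales vary from point to point and are determined by the density of the set.

\begin{proposition}\label{prop:expand}
There exist $\beta,\e_0\in(0,1)$, depending only on $n$ and $p$, with the following property. Let $0<\e\leq\e_0$ and put
\[\lambda(\e)=\exp\big(-\beta\sqrt{\log(1/\e)}\big).\]
Let $A\subset\R^n$ be a Borel set with $|A|\leq\e$, and let $\mu$ be a finite Borel measure on $A$. Then there exists a diffeomorphism $\Phi$ of $\R^n$ such that
\begin{enumerate}
\item $|\Phi(x)-x|\leq\lambda(\e)$ for all $x$, and $\Phi(x)=x$ if $\dist(x,A)\geq\lambda(\e)$;
\item $|(D\Phi)^{-1}|\leq1+\lambda(\e)$ everywhere;
\item $\int_A|(D\Phi)^{-1}|^p\det D\Phi\,d\mu\leq\frac12\mu(A)$.
\end{enumerate}
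\end{proposition}

\begin{proof}
We may assume that $\mu(A)=1$. Put
\[\delta=\lambda(\e)^2,\qquad N=\lceil C_1\log(1/\delta)\rceil,\qquad\G=4^N,\qquad\sigma=\G^{-20}.\]
The constants $C_1\geq1$, $\beta$, and $\e_0$ will be chosen in this order, and the constants $C,c$ below do not depend on them. Note that $\G\geq1/\delta$, and that the choice of $\e_0$ makes $\delta$ as small as we wish. Fix a compact set $Z\subset A$ with $\mu(A\setminus Z)\leq2^{-p-2}\G^{-n}$.

Let $U_N\supset Z$ be an open set with $|U_N|\leq2\e$. For $j=N-1,\dots,0$, let $U_j$ be the union of all balls $B$ with $|B\cap U_{j+1}|>\sigma^n|B|$. Then $U_{j+1}\subset U_j$, and $|U_j|\leq(3/\sigma)^n|U_{j+1}|$ by the Vitali covering lemma. Write $r_j=d_{U_j}$. For $x\in U_j$, the ball $B(x,2r_j(x))$ is not contained in $U_j$. Therefore, for $j<N$,
\begin{equation}\label{eq:scales}
|U_{j+1}\cap B(x,2r_j(x))|\leq\sigma^n|B(x,2r_j(x))|\quad\text{and}\quad r_{j+1}(x)\leq2\sigma r_j(x).
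\end{equation}
Also $r_0\leq C(3/\sigma)^N\e^{1/n}$. Here $N\log(3/\sigma)\leq CC_1^2\log^2(1/\delta)$, while $\log(1/\e)=(2\beta)^{-2}\log^2(1/\delta)$. So if $\beta$ is small in terms of $C_1$, then
\begin{equation}\label{eq:r0}
r_j\leq r_0\leq\delta/N\qquad\text{for all }j.
\end{equation}

We construct diffeomorphisms $\Phi_0,\dots,\Phi_N$ of $\R^n$ with the following properties.
\begin{enumerate}
\item[(P1)] $|D\Phi_j|\leq4^j$ and $|(D\Phi_j)^{-1}|\leq(1+C\delta)^j$ everywhere.
\item[(P2)] $|D^2\Phi_j|\leq\G^7/r_j$ on $U_j$.
\item[(P3)] The measure $d\nu_j=\mathbf 1_Z\,\E(D\Phi_j)\,d\mu$ has mass at most $(1-c)^j\E(I)$.
\item[(P4)] $|\Phi_j(x)-x|\leq j\delta/N$ for all $x$, and $\Phi_j(x)=x$ if $\dist(x,Z)\geq\delta$.
\end{enumerate}
Note that $(1+C\delta)^N\leq1+\sqrt\delta\leq2$ for small $\delta$.

Let $\Phi_0$ be the identity, and suppose that $\Phi_j$ has been constructed for some $j<N$. For $z\in Z$ let $B_z=B(z,\G^{-8}r_j(z))$. These radii are bounded below, and two intersecting balls have radii within a factor $2$ of each other, since $r_j$ is $1$-Lipschitz. Take a maximal disjoint family among the balls $\frac1{10}B_z$. It is finite, the corresponding balls $\frac12B_z$ cover $Z$, and each of the corresponding balls $B_z$ meets at most $C$ others. Hence these balls $B_z$ split into at most $C$ disjoint families. One such family $\mathcal B$ satisfies
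\begin{equation}\label{eq:family}
\sum_{B\in\mathcal B}\nu_j(\tfrac12B)\geq c\,\nu_j(Z).
\end{equation}

Fix $B=B_z\in\mathcal B$ and put $F=D\Phi_j(z)$. On $B$ we have $\frac12r_j(z)\leq r_j\leq2r_j(z)$. So (P2) gives $|D\Phi_j-F|\leq2/\G$ on $B$, and since $|F^{-1}|\leq2$,
\begin{equation}\label{eq:affine}
D\Phi_j=(I+O(\delta))F\quad\text{on }B.
\end{equation}
Let $V=U_{j+1}\cap B(z,2r_j(z))$. By \eqref{eq:scales}, we have $|V|^{1/n}\leq C\G^{-20}r_j(z)\leq\G^{-12}r_j(z)$, and $d_V=r_{j+1}$ on $B$. We can therefore apply Lemma \ref{lem:ball} to $F$, $B$, $V$, and the restriction of $\mu$ to $Z\cap\overline B$. Doing so for every $B\in\mathcal B$, we obtain a diffeomorphism $\theta$ that maps each of these balls onto itself and is the identity outside a compact subset of their union. Define
\[\Phi_{j+1}=\Phi_j\circ\theta.\]

Near every point outside the balls, $\Phi_{j+1}=\Phi_j$. For $x\in B$, \eqref{eq:affine} gives
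\[D\Phi_{j+1}(x)=(I+O(\delta))F\,D\theta(x).\]
Thus (P1) follows from Lemma \ref{lem:ball}(1). By Lemma \ref{lem:ball}(2), \eqref{eq:E2}, and \eqref{eq:affine},
\[\nu_{j+1}(B)\leq(1+C\delta)\nu_j(B)-c\,\nu_j(\tfrac12B).\]
Summing over $\mathcal B$ and using \eqref{eq:family}, we get (P3) for small $\delta$. Property (P4) follows from \eqref{eq:r0}. Outside the balls, (P2) holds because $r_{j+1}\leq r_j$. For $x\in B\cap U_{j+1}$, the chain rule and \eqref{eq:scales} give
\begin{align*}
|D^2\Phi_{j+1}(x)|&\leq|D^2\Phi_j(\theta(x))|\,|D\theta(x)|^2+\G\,|D^2\theta(x)|\\
&\leq\frac{C\G^{11}}{r_j(x)}+\frac{C\G^6}{r_{j+1}(x)}\leq\frac{\G^7}{r_{j+1}(x)}.
\end{align*}
This completes the induction.

Let $\Phi=\Phi_N$. Then (1) and (2) follow from (P4) and (P1). By \eqref{eq:E1} and (P3), the part of the integral in (3) over $Z$ is at most $C(1-c)^N\delta^{-p}$. We choose $C_1$ so that this is at most $\frac14$. By (P1), the part over $A\setminus Z$ is at most $2^p\G^n\mu(A\setminus Z)\leq\frac14$.
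\end{proof}

\subsection{Construction of the reparametrization}

Each use of Proposition \ref{prop:expand} halves the energy of the set where the gradient is still large, and the losses are summable.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Put $\lambda_k=\lambda(2^{-k}\e)$. The series $\sum_{k\geq0}\lambda_k$ converges, and its sum tends to $0$ with $\e$. Fix $\e\leq\e_0$ so that $\sum_k\lambda_k\leq\eta/2$. Then $\prod_k(1+\lambda_k)\leq1+\eta$.

Starting from $g_0=\max\{g,1\}$, we define functions $g_k$ and sets $A_k=\{g_k>1\}$ with
\begin{equation}\label{eq:decay}
\int_{A_k}g_k^p\leq2^{-k}\e.
\end{equation}
Given $g_k$, we have $|A_k|\leq2^{-k}\e$. Let $\varphi_k$ be the diffeomorphism of Proposition \ref{prop:expand} for the number $2^{-k}\e$, the set $A_k$, and the measure $g_k^p\,dx$ on $A_k$. Define $g_{k+1}$ by
\[g_{k+1}(\varphi_k(x))=(1+\lambda_k)^{-1}\,|D\varphi_k(x)^{-1}|\,g_k(x).\]
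The right-hand side is at most $g_k(x)$, so $A_{k+1}\subset\varphi_k(A_k)$. By a change of variables,
\[\int_{A_{k+1}}g_{k+1}^p\leq\int_{A_k}|(D\varphi_k)^{-1}|^p\det D\varphi_k\;g_k^p\,dx\leq2^{-k-1}\e.\]

Let $\Psi_k=\varphi_{k-1}\circ\cdots\circ\varphi_0$. Then
\[|\Psi_{k+1}-\Psi_k|\leq\lambda_k\qquad\text{and}\qquad|\Psi_k(x)-\Psi_k(y)|\geq(1+\eta)^{-1}|x-y|.\]
So the maps $\Psi_k$ converge uniformly to a continuous map $\Psi$ that satisfies the same lower bound. It moves points by at most $\eta/2$, so it is onto by Brouwer's theorem. Hence $\Psi$ is a homeomorphism. Let $h=\Psi^{-1}$. Since $|\Psi_k^{-1}(\Psi(x))-x|\leq2|\Psi(x)-\Psi_k(x)|$, the maps $\Psi_k^{-1}$ converge uniformly to $h$. The set $A_k$ lies within distance $\sum_{i<k}\lambda_i$ of $A_0=\{g>1\}$, so every $\varphi_k$ fixes all points at distance at least $\eta$ from $A_0$. This proves (1).

Let $u$ be as in (2), and let $B$ be a ball with $\overline B\subset h^{-1}(\Omega)$. For large $k$, the function $u_k=u\circ\Psi_k^{-1}$ is defined on $B$, and $u_k\to u\circ h$ uniformly there. By the chain rule,
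\[|\nabla u_k|\leq(1+\eta)g_k\leq(1+\eta)(1+g_k\mathbf 1_{A_k}).\]
By \eqref{eq:decay}, $g_k\mathbf 1_{A_k}\to0$ in $L^1$. Therefore, for every smooth vector field $\zeta$ with compact support in $B$,
\[\Big|\int(u\circ h)\operatorname{div}\zeta\Big|=\lim_{k\to\infty}\Big|\int\nabla u_k\cdot\zeta\Big|\leq(1+\eta)\int|\zeta|.\]
So $u\circ h$ is $(1+\eta)$-Lipschitz on $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\|g\|_p>0$. It suffices to find a Lipschitz homeomorphism $h$ with $\Lip(u\circ h)\leq C\|g\|_p$ for all continuous $u\in W^{1,1}_{\rm loc}(M)$ with $|\nabla u|\leq g$, since we can then take $u=d(z,f(\cdot))$. For $M=\R^n$, apply Theorem \ref{thm:local} with $\eta=\frac12$ to the function $\e^{1/p}g/\|g\|_p$.

Let $M=\Sph^n$. Replacing $g$ by $g+\|g\|_p$, we may assume that $g$ is bounded below, so that the bound for the functions $u\circ h$ also implies that $h$ is Lipschitz. Let $\Pi:\R^n\to\Sph^n\setminus\{\infty\}$ be the inverse of stereographic projection. Put $\langle x\rangle=\max\{1,|x|\}$ and $m=2n/(p-n)$, and define
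\[\Lambda(x)=\Pi(\langle x\rangle^mx),\qquad\tilde g(x)=\langle x\rangle^{-m}g(\Lambda(x)).\]
All singular values of $D\Pi(x)$ are comparable to $\langle x\rangle^{-2}$, and all singular values of $D\Lambda(x)$ are comparable to $\langle x\rangle^{-m-2}$. As $mp=n(m+2)$, we have $\|\tilde g\|_{L^p(\R^n)}\leq C\|g\|_p$. Let $h_0$ be given by Theorem \ref{thm:local} for $\eta=\frac12$ and the function $\e^{1/p}\tilde g/\|\tilde g\|_p$.

If $|\nabla u|\leq g$ on $\Sph^n$ and $y\in\R^n$, then $|\nabla(u\circ\Lambda)|\leq C\langle y\rangle^{-2}\tilde g$ on $B(y,2)$. Hence $u\circ\Lambda\circ h_0$ is $C\langle y\rangle^{-2}\|g\|_p$-Lipschitz on $B(y,1)$. Extend $h=\Lambda\circ h_0\circ\Pi^{-1}$ to a homeomorphism of $\Sph^n$ by $h(\infty)=\infty$. Then $u\circ h$ is continuous, and it is locally $C\|g\|_p$-Lipschitz away from one point. So it is $C\|g\|_p$-Lipschitz on $\Sph^n$.
\end{proof}

\section{Parametrizations of attractors, spheres, and disks}\label{sec:appl}

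We prove Theorem \ref{thm:ifs} in \S\ref{sec:ifs}, Theorem \ref{thm:spheres} in \S\ref{sec:spheres}, and Theorem \ref{thm:isop} in \S\ref{sec:isop}. The first two proofs use the following consequence of Theorem \ref{thm:main}. Let $g$ and $h$ be as in that theorem. If $g\geq a$ on $B(x,r)$ and $r\leq|x-y|$, then
\begin{equation}\label{eq:ball}
ar\leq C(n,p)\,\|g\|_p\,|h^{-1}(x)-h^{-1}(y)|.
\end{equation}
To see this, apply the theorem to the real-valued function $a\min\{|\cdot-x|,r\}$. In the first two subsections, $\lesssim$ denotes inequality up to a constant that may depend on the given spaces and maps, but not on points, words, or scales.

\subsection{Attractors of iterated function systems}\label{sec:ifs}

As in \cite{SV}, we first build a continuous parameterization by inserting copies of the given map into itself. The copies will be far too small for a H\"older estimate, and Theorem \ref{thm:main} corrects this.

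\begin{proof}[Proof of Theorem \ref{thm:ifs}]
Necessity is trivial. For sufficiency, put $\alpha=n/s\leq1$ and $L_i=\Lip(\phi_i)$. Fix $t$ with $\sdim(\mathcal F)<t<s$, so that $\sum_iL_i^t<1$. Choose $z_*,z_i\in[0,1]^n$ with $\gamma(z_*)=o$ and $\gamma(z_i)=\phi_i(o)$.

For $k\in\{1,\dots,n\}$, insert into $[0,1]$ an interval of length $L_i^t$ at the $k$-th coordinate of each $z_i$. This gives a $1$-Lipschitz map $[0,2]\to[0,1]$ and disjoint open intervals of lengths $L_i^t$, on the $i$-th of which the map equals that coordinate. Take the product of these $n$ maps and rescale its domain to $[\frac14,\frac34]^n$. Extend it to a Lipschitz map $\pi:\R^n\to[0,1]^n$ equal to $z_*$ outside $Q=(0,1)^n$. Then $\gamma_0=\gamma\circ\pi$ is $\alpha$-H\"older and equals $o$ outside $Q$. Moreover, there are disjoint open cubes $Q_i\subset Q$ of side $\rho_i=L_i^t/4$ such that $\gamma_0=\phi_i(o)$ on $Q_i$.

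Let $\sigma_i$ be the homothety of positive ratio that maps $Q$ onto $Q_i$. For a word $w=i_1\cdots i_k$ of length $|w|=k\geq0$, let $\phi_w,\sigma_w$ be the corresponding compositions, let $L_w,\rho_w$ be the corresponding products, and put $Q_w=\sigma_w(Q)$. Embed $K$ isometrically in $\ell_\infty$ and define maps on $\R^n$ by
\[f_w=\phi_w\circ\gamma_0\circ\sigma_w^{-1}-\phi_w(o),\qquad f=o+\sum_wf_w.\]
The map $f_w$ vanishes outside $Q_w$ and has norm at most $L_w\diam K$. Since $\sup_iL_i<1$ and cubes of the same generation are disjoint, the series converges uniformly and $f$ is continuous. At a point $x\in Q$, the partial sum over $|w|\leq k$ telescopes to $\phi_w(\gamma_0(\sigma_w^{-1}(x)))$, where $w$ is the longest word with $|w|\leq k$ and $x\in Q_w$. Hence $f(Q_w)\subset\phi_w(K)$ for every $w$. As $K=\bigcup_{|w|=k}\phi_w(K)$ for every $k$, the compact set $f(\overline Q)$ is dense in $K$. So $f(\R^n)=f(\overline Q)=K$.

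Choose $p>n$ so close to $n$ that $sp/n-t(p-n)\geq t$ and $4^{p-n}\sum_iL_i^t<1$. Then $\sum_iL_i^{p/\alpha}\rho_i^{n-p}<1$. Choose $\vartheta>1$ with $\vartheta^p\sum_iL_i^{p/\alpha}\rho_i^{n-p}<1$, and put
\[a_w=\vartheta^{|w|}L_w^{1/\alpha}/\rho_w,\qquad g=\sup_wa_w\mathbf 1_{Q_w}.\]
Then $\int g^p\leq\sum_wa_w^p\rho_w^n<\infty$. Let $h$ be given by Theorem \ref{thm:main}.

Fix $x,y\in\R^n$ and a word $w$. Suppose, by symmetry, that $d_{Q_w}(x)\geq d_{Q_w}(y)$, and let $r=\min\{|x-y|,d_{Q_w}(x)\}$. The map $f_w$ is $\alpha$-H\"older with constant $\lesssim L_w\rho_w^{-\alpha}$ and vanishes outside $Q_w$. So by \eqref{eq:ball},
\[\|f_w(x)-f_w(y)\|\lesssim L_w\rho_w^{-\alpha}r^\alpha=\vartheta^{-\alpha|w|}(a_wr)^\alpha\lesssim\vartheta^{-\alpha|w|}|h^{-1}(x)-h^{-1}(y)|^\alpha.\]
The left-hand side is nonzero for at most two words of each length. Summing over $w$, we see that $f\circ h$ is $\alpha$-H\"older. It maps any cube containing $h^{-1}(\overline Q)$ onto $K$.
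\end{proof}

\subsection{Quasisymmetric spheres}\label{sec:spheres}

Let $f:\Sph^n\to X$ be a quasisymmetric homeomorphism. We use three known facts. The inverse of $f$ is quasisymmetric, and $f$ is $\beta$-H\"older for some $\beta>0$ \cite[Chapters 10 and 11]{Heinonen}. If $X$ is Ahlfors $n$-regular, then there are $q>1$ and $J\in L^q(\Sph^n)$ with $\mathcal H^n(f(E))=\int_EJ$ for all Borel sets $E$; this is the form of Gehring's theorem proved in \cite[Theorem 7.11]{HK}.

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
We may assume that $\diam X=1$.

For (1), fix $t<s$ greater than the upper box dimension of $X$. For $k\geq0$, let $\mathcal N_k$ be a maximal $2^{-k}$-separated subset of $X$, so that $\#\mathcal N_k\lesssim2^{kt}$. For $z\in\mathcal N_k$ put
\[E_{k,z}=f^{-1}(B(z,2^{1-k})),\qquad\rho_{k,z}=\diam E_{k,z}.\]
Since $X$ is connected, $B(z,2^{1-k})$ has diameter at least $2^{-k-1}$, and so $\rho_{k,z}\gtrsim2^{-k/\beta}$. Let
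\[g=\sup_{k,z}2^{-ks/n}\rho_{k,z}^{-1}\mathbf 1_{E_{k,z}}.\]
For $p>n$ close enough to $n$,
\[\int g^p\lesssim\sum_{k,z}2^{-ksp/n}\rho_{k,z}^{n-p}\lesssim\sum_k2^{k(t-sp/n+(p-n)/\beta)}<\infty.\]
Let $h$ be given by Theorem \ref{thm:main}.

Given $x\neq y$, choose $k$ with $2^{2-k}\leq d(f(x),f(y))<2^{3-k}$, and $z\in\mathcal N_k$ with $d(z,f(x))<2^{-k}$. Then $x\in E_{k,z}$ and $y\notin E_{k,z}$. Let $y'$ be a point outside $E_{k,z}$ nearest to $x$, and put $r=|x-y'|\leq|x-y|$. Every $x'\in E_{k,z}$ satisfies
\[d(f(x),f(x'))\leq3\cdot2^{-k}\leq3\,d(f(x),f(y')).\]
Since $f^{-1}$ is quasisymmetric, it follows that $\rho_{k,z}\lesssim r$. Now \eqref{eq:ball} gives
\[d(f(x),f(y))^{s/n}\lesssim2^{-ks/n}\rho_{k,z}^{-1}\,r\lesssim|h^{-1}(x)-h^{-1}(y)|.\]
Thus the homeomorphism $f\circ h$ is $\frac ns$-H\"older.

For (2), let $g$ be the $n$-th root of the uncentered maximal function of $J$. Then $g\in L^{nq}$; let $h$ be given by Theorem \ref{thm:main}. Given $x\neq y$, put $B=B(x,|x-y|)$. By quasisymmetry, $f(B)$ contains a ball of radius comparable to $d(f(x),f(y))$. So $\int_BJ\gtrsim d(f(x),f(y))^n$, and hence $g\gtrsim d(f(x),f(y))/|x-y|$ on $B$. By \eqref{eq:ball}, the homeomorphism $f\circ h$ is Lipschitz.
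\end{proof}

\subsection{Fillings of Lipschitz loops}\label{sec:isop}

Let $\mathbb D$ be the open unit disk. We use the following theorem of Lytchak, Wenger, and Young \cite[Theorem 3.4]{LWY}. Let $X$ be a proper geodesic space with a quadratic isoperimetric inequality. Then there are $p>2$ and $C_0$, depending only on the isoperimetric constant, such that every $L$-Lipschitz map $\gamma:\Sph^1\to X$ is the trace of a map $f\in W^{1,p}(\mathbb D,X)$ with a gradient bound $g$ satisfying $\|g\|_{L^p(\mathbb D)}\leq C_0L$. By Morrey's inequality, $f$ may be taken continuous on $\overline{\mathbb D}$ and equal to $\gamma$ on $\Sph^1$.

\begin{proof}[Proof of Theorem \ref{thm:isop}]
Let $\gamma$, $f$, $g$ be as above, with $L>0$. For $|x|\geq1$ put $f(x)=\gamma(x/|x|)$ and $g(x)=L$. The two definitions of $f$ agree on $\Sph^1$, so $f$ is continuous on $\R^2$ and has gradient bound $g$.

Let $\e=\e(2,p,\frac12)$ be the constant of Theorem \ref{thm:local}, and put $C_1=\max\{1,C_0\e^{-1/p}\}$. The function $g_1=g/(C_1L)$ satisfies
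\[\{g_1>1\}\subset\mathbb D\qquad\text{and}\qquad\int_{\{g_1>1\}}g_1^p\leq\e.\]
Theorem \ref{thm:local} gives a homeomorphism $h$ of $\R^2$, equal to the identity where $|x|\geq\frac32$, such that $f\circ h$ is $\frac32C_1L$-Lipschitz. The map $x\mapsto f(h(2x))$ is then a $3C_1L$-Lipschitz extension of $\gamma$ to $\overline{\mathbb D}$.
\end{proof}

\end{document}
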